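# Packing bounds via agreement on stars: The ball is not the worst convex body in dimension 24

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ulam conjectured that no convex body in three dimensions packs less densely than the ball. We prove that the corresponding statement is false in dimension 24. There are smooth, centrally symmetric convex bodies of revolution, arbitrarily close to the ball, whose optimal packing density is strictly below $\pi^{12}/12!$, even when each copy may be rotated independently. Such a result was previously known for lattice packings. We bound the density by a convex combination of problems on stars, one for each body in the packing, and show that the bound can be tight to first order only if all the stars share an optimal configuration. A Fourier analysis on the Leech lattice then shows that, for a suitable body, no shared configuration exists.

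**Keywords:** Congruent packings; convex bodies; Leech lattice; linear programming bounds; spherical designs; tree agreement; Ulam's packing conjecture.

## I. Introduction

For a convex body $K\subset\mathbb R^d$, let $\delta(K)$ be the largest fraction of space that congruent copies of $K$ can fill without overlapping. A basic problem in discrete geometry is to determine which bodies make $\delta(K)$ smallest. Ulam conjectured that for $d=3$ the answer is the ball [10], and the same question arises in every dimension [12], [13].

In the plane the disk is not the worst shape. Reinhardt's smoothed octagon has a lower lattice packing density [15], and for centrally symmetric planar bodies no packing is denser than the best lattice packing [9]. The second fact fails for $d\ge3$, already for ellipsoids [2]. To show that a body packs worse than the ball, one must therefore control arbitrary positions together with an independent rotation of every copy. To our knowledge, this has not been done in any dimension $d\geq 3$.

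### A. Overview

We settle the question in dimension 24. Theorem 1 gives convex bodies $K_\varepsilon$, within distance $O(\varepsilon)$ of the unit ball $B$, such that
$$\delta(K_\varepsilon)\le(1-c\varepsilon)\,\delta(B)$$
for a constant $c>0$ and all small $\varepsilon>0$. Thus the ball is not even a local minimizer of $\delta$.

Our argument resembles, and takes the language of agreement from, the work of Wainwright, Jaakkola and Willsky on MAP estimation [16]. They bound an optimization problem on a graph with cycles by a convex combination of problems on trees, and they show that the bound is tight exactly when the trees share an optimum. They use agreement among the trees to certify a solution. We use the absence of agreement to prove a strict inequality.

Our graph is the contact graph of a packing, the variable at each node is the position and orientation of a body, and the trees are the stars centered at the nodes. We choose the body so that each star, considered alone, has the same first-order optimal value as it has for the ball. It then remains to prove that the stars cannot all be optimal at once.

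For this purpose, the radial function of $K_\varepsilon$ is perturbed by a spherical harmonic of degree two and by a much smaller one of degree six. The first forces all the bodies in an agreeing configuration to be nearly parallel. The second cannot be accommodated by nearly parallel bodies.

### B. Notes and related developments

The closest earlier work is that of Kallus [12]. He proved that the three-dimensional ball is a local minimizer among centrally symmetric bodies. He also found, in dimensions 4 through 8 and 24, nearly spherical bodies whose *lattice* packing density is below that of the ball. His result does not bound packings in which the copies have different orientations. The idea of perturbing the ball by spherical harmonics and testing the perturbation on the minimal vectors of a lattice is also found in his work.

We rely on the linear programming bound of Cohn and Elkies [4], and on the optimal auxiliary function in dimension 24 constructed by Cohn, Kumar, Miller, Radchenko and Viazovska [5]. Lemma 2 adapts the uniqueness argument of [4, Sec. 8]. Stability theorems of a similar kind, for packings of balls, were proved by Böröczky, Radchenko and Ramos [3]. Other methods for bounding the density of congruent packings appear in [11], [14]. They have not produced a bound below the density of the ball.

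### C. Outline

Section II collects background. Section III derives the upper bound and the agreement condition that is necessary for its tightness. Section IV shows that this condition fails for a particular body. Section V states and proves the main theorem, and Section VI discusses what remains open. Three proofs are deferred to the appendices.

## II. Preliminaries

Throughout, we work in $\mathbb R^{24}$, with unit ball $B$ and unit sphere $\mathbb S$. For a symmetric matrix $Q$ we write $Q[v]=\langle v,Qv\rangle$.

### A. Spherical harmonics and the Leech lattice

For a polynomial $P$, let $[P]_4$ denote the degree-four harmonic component of its restriction to $\mathbb S$. If $P$ is a quartic form, then $[P]_4=0$ if and only if $|x|^2$ divides $P$. The polynomial $|x|^2$ is irreducible over $\mathbb C$.

A finite subset of a sphere is a *$t$-design* if every polynomial of degree at most $t$ has the same average over the subset as over the sphere. Let $\Lambda$ be the Leech lattice, and let $V$ be its set of $N=196560$ minimal vectors. We use the following facts [1], [6], [7], [8].

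- **(L1)** Up to isometry, $\Lambda$ is the only even unimodular lattice in $\mathbb R^{24}$ with no vector of squared length 2. The vectors in $V$ have length 2 and generate $\Lambda$. All other nonzero vectors of $\Lambda$ have length at least $\sqrt6$.
- **(L2)** The set $V$ is an 11-design.
- **(L3)** For $v\in V$, the 4600 vectors $w-v/2$ with $w\in V$ and $\langle w,v\rangle=2$ form a 7-design on the sphere of radius $\sqrt3$ in $v^\perp$.

In the standard coordinates, $V$ contains
$$b_1=(3,-1,\dots,-1)/\sqrt8,\qquad b_i=(4e_1-4e_i)/\sqrt8\quad(2\le i\le24).$$
These vectors have pairwise inner product 2. Hence they form a basis of $\mathbb R^{24}$, and $b_i-b_j\in V$ for $i\ne j$.

### B. The auxiliary function

We use the convention $\widehat f(k)=\int f(x)e^{-2\pi i\langle k,x\rangle}dx$. The paper [5] constructs a radial Schwartz function $f$ with the following properties.

- **(F1)** $f(0)=\widehat f(0)=1$, and $\widehat f\ge0$ everywhere.
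- **(F2)** For $r>2$, we have $f(r)=-\sin^2(\pi r^2/2)\,F(r)$, where $F$ is continuous and strictly positive.

In [5], the function $F$ is given as the Laplace transform of a nonzero function of one sign. A consequence of these properties is that a packing of unit balls has at most one center per unit volume. Thus $\delta(B)=\operatorname{vol}(B)=\pi^{12}/12!$.

We also need the slope of $f$ at 2. Poisson summation gives
$$\sum_{x\in\Lambda}f(sx)=s^{-24}\sum_{x\in\Lambda}\widehat f(x/s).$$
At $s=1$, this shows that $\widehat f$ vanishes on $\Lambda\setminus\{0\}$. Since $\widehat f\geq 0$, its gradient vanishes there too. Differentiating at $s=1$ therefore gives $2Nf'(2)=-24$. Thus
$$f(2)=0,\qquad f'(2)=-\kappa,\qquad \kappa:=12/N>0. \tag{1}$$

Finally, fix a Schwartz function $g\ge0$ with $\int g=1$ whose Fourier transform is supported in a ball on which $\widehat f\ge1/2$. One may take $g=|\psi|^2$, where $\widehat\psi$ is smooth and supported near the origin. Since $|\widehat g|\le1$, we have
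$$\widehat f\ge\tfrac12|\widehat g|^2. \tag{2}$$

### C. Nearly spherical bodies and their packings

A *profile* is an even polynomial $\varphi$ of degree at most 10 such that $\xi\mapsto\varphi(\langle e_1,\xi\rangle)$ has mean zero on $\mathbb S$. It defines the bodies
$$K_\varepsilon=\{s\xi:\ \xi\in\mathbb S,\ 0\le s\le1+\varepsilon\varphi(\langle e_1,\xi\rangle)\}.$$
For small $\varepsilon$, the boundary is smooth and $C^2$-close to $\mathbb S$, so $K_\varepsilon$ is convex. It is a centrally symmetric body of revolution. Because the profile has mean zero,
$$\operatorname{vol}(K_\varepsilon)=(1+O(\varepsilon^2))\operatorname{vol}(B). \tag{3}$$

A congruent copy of $K_\varepsilon$ is specified by its center $x$ and its axis $a_x\in\mathbb S$. For two centers of a packing, put $\xi_{xy}=(y-x)/|y-x|$. The parts of the segment $[x,y]$ that lie in the interiors of the two bodies are disjoint, so
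$$\sigma_{xy}:=|x-y|-2-\varepsilon\varphi(\langle a_x,\xi_{xy}\rangle)-\varepsilon\varphi(\langle a_y,\xi_{xy}\rangle)\ \ge\ 0. \tag{4}$$
This is the only geometric constraint that we use.

Any packing can be cut off at a large cube and repeated periodically, so $\delta(K_\varepsilon)$ is the supremum of the densities of periodic packings. For a periodic packing, let $X$ be the set of centers, let $\rho$ be their number per unit volume, and let $\operatorname{av}_x$ denote the average over the centers in one period.

Constants $C$ may depend on $\varphi$, but not on $\varepsilon$ or on the packing. Each body contains a concentric ball of radius $1-C\varepsilon$. Hence $\rho\le1+C\varepsilon$, and any ball of radius $R$ contains at most $C_R$ centers.

## III. Upper bounds via convex combinations

For $a\in\mathbb S$ and $v\in V$, define
$$\Phi_a(v)=\varphi(\langle a,v\rangle/2).$$
By (L2),
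$$\sum_{v\in V}\Phi_a(v)=0\qquad\text{for every }a\in\mathbb S. \tag{5}$$

The following informal picture guides the argument. Place a body with axis $a_x$ at $x+2\varepsilon u_x$ for each $x\in\Lambda$. To first order, the edge from $x$ to $x+v$ is lengthened by $\varepsilon\langle u_{x+v}-u_x,v\rangle$, and the loss in density is proportional to the mean elongation. Divide each elongation between the two ends of the edge. The mean elongation is then a uniform convex combination of costs attached to stars.

The star at $x$ requires a share of at least $\varepsilon\Phi_{a_x}(v)$ in direction $v$. By (5), its optimal cost is zero whatever its axis. All the stars are optimal together only when every one of these requirements holds with equality. This motivates the following condition.

**Star agreement.** A profile $\varphi$ *admits agreement* if there are maps $a:\Lambda\to\mathbb S$ and $u:\Lambda\to\mathbb R^{24}$ such that
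$$\langle u_{x+v}-u_x,v\rangle=\Phi_{a_x}(v)+\Phi_{a_{x+v}}(v)\qquad\text{for all }x\in\Lambda,\ v\in V. \tag{6}$$

**Example 1 (Ellipsoids).** Let $\varphi(t)=t^2-1/24$. Then $\Phi_a(v)=Q_a[v]$, where
$$Q_a=\tfrac14\big(aa^{T}-\tfrac1{24}I\big).$$
A constant axis $a$ and the displacement $u_x=2Q_ax$ solve (6). This reflects the fact that a linear image of the Leech packing is a packing of ellipsoids with the same density. $\diamondsuit$

We now make this picture rigorous for packings that are not assumed to resemble a lattice.

### A. Convex combinations of stars

By (1), there is $C_0>0$ such that $-f(2+s)\ge\kappa s-C_0s^2$ for $|s|\le1/4$. Fix $r_0=\min\{1/4,\ \kappa/(8C_0)\}$. Call two distinct centers *neighbors*, written $x\sim y$, if $|x-y|<2+r_0$. Define the cost of the star at $x$, and a residual for each pair of distinct centers, by
$$A_x=\sum_{y\sim x}\varphi(\langle a_x,\xi_{xy}\rangle),\qquad c_{xy}=\begin{cases}\kappa\sigma_{xy}/2,&x\sim y,\\-f(x-y),&\text{otherwise.}\end{cases}$$
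Then $|A_x|\le C$ and $c_{xy}\ge0$.

Let $D(z)=\sum_{y\in X}g(z-y)$, and let $\operatorname{Var}D$ be the mean of $(D-\rho)^2$ over a period. The total residual is
$$\mathcal R=\operatorname{av}_x\sum_{y\ne x}c_{xy}+\tfrac14\operatorname{Var}D\ \ge0.$$

**Lemma 1.** *For all sufficiently small $\varepsilon>0$, every periodic packing by copies of $K_\varepsilon$ satisfies*
$$1-\rho\ \ge\ 2\kappa\varepsilon\operatorname{av}_xA_x+\mathcal R-C\varepsilon^2. \tag{7}$$
*Moreover, distinct centers with $|x-y|\le R$ satisfy*
$$\operatorname{dist}(|x-y|^2,2\mathbb Z)^2\le C_R\,(c_{xy}+\varepsilon^2). \tag{8}$$

*Proof.* Let $\Gamma$ be the period lattice. For $k\in\Gamma^*$, put $S(k)=\operatorname{av}_xe^{2\pi i\langle k,x\rangle}$. Poisson summation and (F1) give
$$1-\rho=\operatorname{av}_x\sum_{y\ne x}\big(-f(x-y)\big)+\rho\sum_{k\in\Gamma^*\setminus\{0\}}\widehat f(k)|S(k)|^2. \tag{9}$$
By Parseval's identity, $\operatorname{Var}D=\rho^2\sum_{k\ne0}|\widehat g(k)|^2|S(k)|^2$. By (2) and $\rho\le2$, the last term of (9) is at least $\frac14\operatorname{Var}D$.

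Now let $x\sim y$, and put $s=|x-y|-2$. For small $\varepsilon$ we have $|s|\le1/4$ and $0\le\sigma_{xy}\le2r_0$. Therefore
$$C_0s^2\le2C_0\sigma_{xy}^2+C\varepsilon^2\le\tfrac{\kappa}{2}\sigma_{xy}+C\varepsilon^2.$$
Together with (4), this yields
$$-f(x-y)\ge\kappa\varepsilon\big[\varphi(\langle a_x,\xi_{xy}\rangle)+\varphi(\langle a_y,\xi_{xy}\rangle)\big]+c_{xy}-C\varepsilon^2.$$
Substitute this bound into (9), and transfer the term involving $a_y$ from the star at $x$ to the star at $y$. By periodicity and the evenness of $\varphi$, this reparameterization leaves the average unchanged. The result is (7).

For neighbors, (8) follows from $\big||x-y|^2-4\big|\le C(\sigma_{xy}+\varepsilon)$ and $\sigma_{xy}\le1$. For other pairs it follows from (F2), since $|\sin(\pi s/2)|\ge\operatorname{dist}(s,2\mathbb Z)$. $\blacksquare$

### B. Tightness of the upper bound

A small residual forces the packing to resemble $\Lambda$ near most of its centers. We need this fact in the following form.

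**Lemma 2.** *Consider periodic packings $X_j$ by copies of $K_{\varepsilon_j}$, with $\varepsilon_j\to0$, $\rho_j\to1$ and $\tau_j:=\mathcal R_j+\varepsilon_j^2\to0$. Let $Z_j\subseteq X_j$ be periodic subsets, each containing at least a fixed fraction $\zeta>0$ of the centers.*

*After passing to a subsequence and moving each packing by an isometry, we can assign to each $x\in\Lambda$ centers $p_j(x)\in X_j$, defined for large $j$, with the following properties.*

*(a) We have $p_j(0)=0\in Z_j$ and $p_j(x)=x+O(\sqrt{\tau_j})$.*

*(b) The axis at $p_j(x)$ converges to some $a_x\in\mathbb S$.*

*(c) For large $j$, the neighbors of $p_j(x)$ are exactly the points $p_j(x+v)$ with $v\in V$. Each of these pairs has $\sigma=O(\tau_j)$.*

*The implied constants may depend on $x$ and $\zeta$.*

*Proof.* See Appendix A. $\blacksquare$

**Proposition 1 (Star agreement).** *If $\varphi$ does not admit agreement, then there are $c,\varepsilon_0>0$ such that every periodic packing by copies of $K_\varepsilon$, with $0<\varepsilon<\varepsilon_0$, has $\rho\le1-c\varepsilon$.*

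*Proof.* Suppose that the conclusion fails. Then there are periodic packings with $\varepsilon_j\to0$ and $1-\rho_j\le\varepsilon_j/j$. In particular, $\rho_j\to1$. Since the star costs are bounded, (7) gives $\tau_j=O(\varepsilon_j)$.

We first show that $\operatorname{av}_x|A_x|\to0$. Otherwise, along a subsequence and for some $\zeta>0$, the set $Z_j=\{x:|A_x|\ge\zeta\}$ contains at least a fraction $\zeta$ of the centers. Apply Lemma 2 to these sets. The cost of the star at $p_j(0)$ converges to $\sum_v\Phi_{a_0}(v)$, which is zero by (5). This contradicts $p_j(0)\in Z_j$.

Returning to (7), we obtain the stronger estimate
$$\tau_j=o(\varepsilon_j).$$
Apply Lemma 2 again, now with $Z_j=X_j$, and write $p_j(x)=x+w_j(x)$. Fix $x\in\Lambda$ and $v\in V$. By (a), terms quadratic in $w_j$ are $O(\tau_j)$, so
$$|p_j(x+v)-p_j(x)|=2+\tfrac12\langle w_j(x+v)-w_j(x),v\rangle+o(\varepsilon_j).$$
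By (4), (b) and (c), the same distance equals
$$2+\varepsilon_j\big[\Phi_{a_x}(v)+\Phi_{a_{x+v}}(v)\big]+o(\varepsilon_j).$$
Thus $w_j/(2\varepsilon_j)$ satisfies each equation of (6) up to an error that tends to zero.

With the limiting axes held fixed, (6) is a linear system for $u$. The range of a linear map between finite-dimensional spaces is closed, so every finite subsystem has an exact solution. Regard the left sides of (6) as finitely supported linear forms in $u$. The right sides then define a linear functional on the span of these forms. Any extension of this functional to all finitely supported forms is a solution of the whole system. Hence $\varphi$ admits agreement. $\blacksquare$

## IV. Fourier analysis of the agreement equations

In this section we construct a profile that does not admit agreement. The difficulty is that the axes are arbitrary, so the two terms on the right side of (6) might cancel or combine in an irregular way.

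### A. Choice of the profile

Let
$$h(t)=t^6-\frac{15}{32}t^4+\frac3{64}t^2-\frac1{1792}.$$
This is the monic Gegenbauer polynomial of degree six for $\mathbb R^{24}$. Thus $h(\langle a,\xi\rangle)$ is a spherical harmonic of degree six in $\xi$. We consider the profiles
$$\varphi_\eta(t)=t^2-\tfrac1{24}+\eta\,h(t). \tag{10}$$
For these profiles,
$$\Phi_a(v)=Q_a[v]+\eta H_a(v),\qquad H_a(v):=h(\langle a,v\rangle/2),$$
where $Q_a$ is the traceless matrix of Example 1.

Let $\mathcal H$ be the space of complex functions on $V$ that are orthogonal, on $V$, to all polynomials of degree at most five. By (L2), $H_a\in\mathcal H$. Since $h$ is even and $(\langle a,v\rangle/2)^2=Q_a[v]+1/24$, we also have
$$\|H_a-H_{a'}\|\le C\|Q_a-Q_{a'}\|. \tag{11}$$

**Lemma 3.** *We have $\min_{a\in\mathbb S}\|H_a\|>0$.*

*Proof.* By compactness, it suffices to show that $H_a\ne0$ for each $a$. The polynomial $h$ changes sign on each of the intervals
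$$(0.11,0.12),\qquad(0.34,0.36),\qquad(0.57,0.58).$$
Its six zeros are therefore $\pm t_1,\pm t_2,\pm t_3$, with one $t_i$ in each interval. The sum of two positive zeros lies in $(0.22,0.24)$, lies in $(0.45,0.48)$, or exceeds $0.68$. Consequently no zero of $h$ is the sum of two zeros.

If $H_a$ vanished at $b_2$, $b_3$ and $b_2-b_3$, then linearity of $v\mapsto\langle a,v\rangle$ would produce such a relation. $\blacksquare$

The next lemma allows us to take the Fourier transform of a solution of (6).

**Lemma 4.** *If $\langle u_{x+v}-u_x,v\rangle$ is bounded over $x\in\Lambda$ and $v\in V$, then $|u_x|=O(1+|x|^2)$.*

*Proof.* See Appendix B. $\blacksquare$

### B. The symbol

Let $\mathbb T=\mathbb R^{24}/2\pi\Lambda$. Since $\Lambda$ is self-dual, its characters are the functions $e^{i\langle k,x\rangle}$ with $k\in\mathbb T$. Write $\theta_v=\langle k,v\rangle$. For $u\in\mathbb C^{24}$, a complex traceless symmetric matrix $Q$, and $G\in\mathcal H$, define a function on $V$ by
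$$M_k(u,Q,G)(v)=(e^{i\theta_v}-1)\langle u,v\rangle-(e^{i\theta_v}+1)\big(Q[v]+G(v)\big).$$
Here the inner product is extended bilinearly.

We need two injectivity statements. The first concerns the ellipsoidal part alone and holds at every nonzero frequency.

**Lemma 5.** *For every $k\ne0$ in $\mathbb T$, the map $(u,Q)\mapsto M_k(u,Q,0)$ is injective.*

*Proof.* See Appendix C. $\blacksquare$

The second includes the part of degree six and holds at low frequencies.

**Lemma 6.** *There is $k_0>0$ such that $M_k$ is injective whenever $0<|k|<k_0$.*

*Proof.* For small $k$, the equation $M_k(u,Q,G)=0$ reads
$$i\tan(\theta_v/2)\,\langle u,v\rangle=Q[v]+G(v)\qquad(v\in V).$$
Expand $\tan(\theta/2)=\theta/2+\theta^3/24+O(|\theta|^5)$, and pair both sides on $V$ with the harmonic polynomials of degree four. By (L2), the quadratic forms $\theta_v\langle u,v\rangle$ and $Q[v]$ contribute nothing. By the definition of $\mathcal H$, neither does $G$. Using (L2) once more for the quartic term, we obtain
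$$\big\|[\langle k,\cdot\rangle^3\langle u,\cdot\rangle]_4\big\|\le C|k|^5|u|.$$

A nonzero product of linear forms is not divisible by $|x|^2$. By homogeneity and compactness, the left side is therefore at least $c|k|^3|u|$ for some $c>0$. Hence $u=0$ when $k$ is small and nonzero. Then $Q[\cdot]+G=0$ on $V$. The two summands are orthogonal, so both vanish, and (L2) gives $Q=0$. $\blacksquare$

### C. Failure of agreement

**Proposition 2.** *There is $\eta_0>0$ such that $\varphi_\eta$ does not admit agreement for any $0<|\eta|\le\eta_0$.*

*Proof.* Suppose that $(a,u)$ solves (6) for $\varphi_\eta$ with $\eta\ne0$. Write $Q_x=Q_{a_x}$ and $H_x=H_{a_x}$. In this proof, constants do not depend on $\eta$ or on the solution.

The fields $Q$ and $H$ are bounded, and $u$ has polynomial growth by Lemma 4. Their Fourier transforms, defined by $\widehat u(k)=\sum_xu_xe^{-i\langle k,x\rangle}$ and likewise for $Q$ and $H$, are thus distributions on $\mathbb T$. Equation (6) becomes
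$$M_k(\widehat u,\widehat Q,\eta\widehat H)=0. \tag{12}$$

Fix a smooth function $\beta$ on $\mathbb T$ that equals 1 near zero and is supported in $\{|k|<k_0\}$. Let $u^0,Q^0,H^0$ be the fields obtained by multiplying the three transforms by $\beta$. This operation is convolution with a rapidly decreasing sequence $(\beta_y)_{y\in\Lambda}$ whose sum is 1.

*Low frequencies.* By Lemma 6, $M_k$ has the smooth left inverse $(M_k^*M_k)^{-1}M_k^*$ on $\{0<|k|<k_0\}$. By (12), all three transforms vanish on that set. Hence $u^0,Q^0,H^0$ have transforms supported at zero, and so they are polynomials. The fields $Q^0$ and $H^0$ are bounded and are therefore constant. Convolving (6) with $(\beta_y)$ gives
$$\langle u^0_{x+v}-u^0_x,v\rangle=2Q^0[v]+2\eta H^0(v).$$

For fixed $v$, the polynomial $s\mapsto\langle u^0_{sv},v\rangle$ has constant first differences at the integers, so it is affine. Its slope is $\langle Jv,v\rangle$, where $J$ is the derivative of $u^0$ at the origin. It follows that
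$$2\eta H^0(v)=\langle Jv,v\rangle-2Q^0[v].$$
Thus $H^0$ is a quadratic form on $V$. Since $H^0\in\mathcal H$, we conclude that
$$H^0=0. \tag{13}$$

*High frequencies.* By Lemma 5, the map $(u,Q)\mapsto M_k(u,Q,0)$ has a smooth left inverse on $\mathbb T\setminus\{0\}$. Applying it to (12) gives
$$(1-\beta)\widehat Q=\eta\,m\,\widehat H,$$
where $m$ is a smooth matrix-valued function on $\mathbb T$ that depends only on $\beta$. The Fourier coefficients of $m$ are absolutely summable and $H$ is uniformly bounded. Therefore
$$\sup_x\|Q_x-Q^0\|\le C|\eta|.$$
By (11), this implies
$$\sup_{x,y}\|H_x-H_y\|\le C|\eta|. \tag{14}$$

Finally, (13), (14) and $\sum_y\beta_y=1$ give
$$\|H_x\|=\|H_x-H^0\|=\Big\|\sum_y\beta_y(H_x-H_{x-y})\Big\|\le C|\eta|.$$
For sufficiently small $|\eta|$, this contradicts Lemma 3. $\blacksquare$

## V. Bodies that pack worse than the ball

**Theorem 1.** *Fix $0<|\eta|\le\eta_0$, and let $K_\varepsilon\subset\mathbb R^{24}$ be the body with radial function*
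$$1+\varepsilon\Big(t^2-\tfrac1{24}+\eta\,h(t)\Big),\qquad t=\langle e_1,\xi\rangle.$$
*There is $c>0$ such that, for all sufficiently small $\varepsilon>0$, the body $K_\varepsilon$ is convex and*
$$\delta(K_\varepsilon)\le(1-c\varepsilon)\,\frac{\pi^{12}}{12!}<\delta(B).$$

*Proof.* By Proposition 2, the profile $\varphi_\eta$ does not admit agreement. By Proposition 1, there is $c'>0$ such that every periodic packing has $\rho\le1-c'\varepsilon$. By (3), the density of such a packing satisfies
$$\rho\operatorname{vol}(K_\varepsilon)\le(1-c'\varepsilon)(1+C\varepsilon^2)\operatorname{vol}(B).$$
Take the supremum over periodic packings, and set $c=c'/2$. $\blacksquare$

*Remark:* The linear order of the loss is best possible. Indeed, $K_\varepsilon\subseteq(1+C\varepsilon)B$, so a dilated Leech lattice gives $\delta(K_\varepsilon)\ge(1-C'\varepsilon)\delta(B)$.

**Corollary 1.** *Every Hausdorff neighborhood of the ball in $\mathbb R^{24}$ contains a nonempty open set of convex bodies $K$ with $\delta(K)<\delta(B)$. In particular, some convex polytopes pack worse than the ball.*

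*Proof.* Suppose that $(1-s)K_\varepsilon\subseteq K\subseteq(1+s)K_\varepsilon$. Every packing by copies of $K$ contains a packing by copies of $(1-s)K_\varepsilon$. Hence
$$\delta(K)\le\Big(\frac{1+s}{1-s}\Big)^{24}\delta(K_\varepsilon),$$
which is less than $\delta(B)$ when $s$ is small. $\blacksquare$

## VI. Discussion

We bounded the packing density of a nearly spherical body by a convex combination of star problems. Equality to first order requires a configuration of positions and axes that is optimal for every star. For the profile (10) there is no such configuration, and so the analogue of Ulam's conjecture is false in dimension 24.

Several questions remain. The proof uses compactness, and it gives no numerical values for $\eta_0$, $c$ or the admissible range of $\varepsilon$. It does not bear on Ulam's original conjecture in dimension three. It also leaves dimension eight open: the roots of $E_8$ form only a 7-design, whereas Lemmas 5 and 6 use moments of higher degree. Finally, we do not know which convex body in $\mathbb R^{24}$ has the smallest packing density.

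## Appendix

### A. Proof of Lemma 2

*Choice of a base point.* For $x\in X_j$ and an integer $R\ge1$, set
$$E_{j,R}(x)=\sum_{\substack{y\in X_j\\|y-x|\le R}}\ \sum_{y'\ne y}c_{yy'}+\int_{|z-x|\le R}(D_j(z)-\rho_j)^2\,dz.$$
Each point of space lies within distance $R$ of at most $C_R$ centers, and $\rho_j\to1$. Hence $\operatorname{av}_xE_{j,R}(x)\le C'_R\tau_j$.

By Markov's inequality, the bound
$$E_{j,R}(x)\le2^{R+1}C'_R\tau_j/\zeta \tag{15}$$
fails for at most a fraction $\zeta/2^{R+1}$ of the centers. Thus some center in $Z_j$ satisfies (15) for all $R$ simultaneously. Translate this center to the origin.

*Identification of the limit.* The sets $X_j$ are uniformly separated, so a subsequence converges locally to a set $Y$ that contains zero. By (4), distinct points of $Y$ are at distance at least 2. By (8) and (15), all squared distances in $Y$ are even integers.

Since $g$ is a Schwartz function, $D_j$ converges locally uniformly, and (15) gives
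$$\sum_{y\in Y}g(z-y)=1\qquad\text{for all }z. \tag{16}$$
In particular, $Y$ is not contained in a hyperplane.

Let $L$ be the additive group generated by $Y$. Its inner products are integers and its squared lengths are even. It lies in the dual of the lattice generated by any basis chosen from $Y$, so it is discrete. Thus $L$ is an even integral lattice, and its covolume is at least 1.

The continuous periodic function $\sum_{y\in L}g(z-y)$ is at least 1 by (16), and its mean is the reciprocal of the covolume. It follows that the covolume is 1 and that this function is identically 1. Since $g$ is nonnegative and not identically zero, comparison with (16) gives $L=Y$. By (L1), we may apply a fixed orthogonal map and assume that $Y=\Lambda$.

*Rate of convergence.* Let $p_j(x)$ be the center that converges to $x\in\Lambda$. By (8) and (15),
$$|p_j(x)-p_j(y)|^2=|x-y|^2+O(\sqrt{\tau_j}).$$
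Since $p_j(0)=0$, the corresponding estimate holds for inner products.

Let $P_j$ be the linear map that sends each $b_i$ to $p_j(b_i)$. Then $P_j\to I$ and $P_j^TP_j=I+O(\sqrt{\tau_j})$. By polar decomposition, a further rotation tending to the identity makes $P_j=I+O(\sqrt{\tau_j})$. Every point $p_j(x)$ is determined by its inner products with the vectors $p_j(b_i)$, and (a) follows.

A diagonal subsequence gives (b). The first assertion in (c) holds because $2<2+r_0<\sqrt6$, and the second follows from (15). $\blacksquare$

### B. Proof of Lemma 4

We use a discrete form of the classical identity that expresses the second derivatives of a displacement through its strain. Put $u^i_x=\langle u_x,b_i\rangle$, and let $\partial_i$ be the forward difference along $b_i$.

By hypothesis, $\partial_iu^i$ is bounded. Since $b_i-b_j\in V$ for $i\neq j$, the quantity
$$\langle u_{x+b_i}-u_{x+b_j},b_i-b_j\rangle=\big(\partial_iu^i+\partial_ju^j-\partial_iu^j-\partial_ju^i\big)_x$$
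is bounded too. Therefore $s_{ij}=\partial_iu^j+\partial_ju^i$ is bounded for all $i,j$. The identity
$$2\,\partial_j\partial_lu^i=\partial_js_{il}+\partial_ls_{ij}-\partial_is_{jl}$$
now shows that all second differences are bounded. Thus $u$ grows at most quadratically on each of the finitely many cosets of $\sum_i\mathbb Zb_i$ in $\Lambda$. $\blacksquare$

### C. Proof of Lemma 5

Fix a representative of $k$ in $\mathbb R^{24}$. The equation $M_k(u,Q,0)=0$ is equivalent to $\cos(\theta_v/2)Q[v]=i\sin(\theta_v/2)\langle u,v\rangle$ for all $v\in V$. After absorbing the factor $i$ into $u$ and separating real and imaginary parts, it suffices to treat real $u$ and real traceless symmetric $Q$ that satisfy
$$\cos(\theta_v/2)\,Q[v]=\sin(\theta_v/2)\,\langle u,v\rangle\qquad(v\in V). \tag{17}$$

*Step 1: Elimination of the frequency.* By (17), the number $\omega(v)=\langle u,v\rangle+iQ[v]$ is a real multiple of $e^{i\theta_v/2}$. Fix $v\in V$, and let $y$ be one of the vectors in (L3). Both $v/2+y$ and $v/2-y$ belong to $V$, and their phases add up to $\theta_v$. Hence
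$$\omega(v/2+y)\,\omega(v/2-y)\,\overline{\omega(v)}\in\mathbb R. \tag{18}$$

Put $\xi=v/2$, and define
$$p=Q[\xi],\qquad r=|Q\xi|^2,\qquad \mu=\langle u,\xi\rangle,\qquad T=\operatorname{tr}Q^2,$$
$$l=\langle u,y\rangle,\qquad b=2\langle Q\xi,y\rangle,\qquad q=Q[y].$$
Then $\omega(v/2\pm y)=\mu+i(p+q)\pm(l+ib)$ and $\omega(v)=2\mu+4ip$. Setting the imaginary part of (18) to zero and dividing by 4 gives
$$\mu^2q-\mu lb+p\big((p+q)^2+l^2-b^2\big)=0. \tag{19}$$

*Step 2: Averaging over $y$.* The compression of $Q$ to $v^\perp$ has trace $-p$ and squared Frobenius norm $T-2r+p^2$. By (L3) and the second and fourth moments of a sphere in 23 dimensions, the averages over $y$ are
$$\mathbb E\,q=-\tfrac3{23}p,\qquad \mathbb E\,q^2=\tfrac9{575}\big(3p^2+2T-4r\big),\qquad \mathbb E\,b^2=\tfrac{12}{23}(r-p^2),$$
$$\mathbb E\,l^2=\tfrac3{23}\big(|u|^2-\mu^2\big),\qquad \mathbb E\,lb=\tfrac6{23}\big(\langle Qu,\xi\rangle-\mu p\big).$$
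Substitute these values into (19) and multiply by 575. We find that
$$W(\xi):=75\big(|u|^2p-2\langle u,\xi\rangle\langle Qu,\xi\rangle\big)+p\big(752p^2-336r+18T\big) \tag{20}$$
vanishes at every $\xi\in V/2$. From now on, regard $p$ and $r$ as quadratic forms in $\xi$. The polynomial $W$ has degree at most six. By (L2), it is therefore orthogonal on $\mathbb S$ to all polynomials of degree at most five.

*Step 3: The component of degree four.* Since $Q$ is traceless, the Laplacian satisfies $\Delta(p^3)=6p|\nabla p|^2=24pr$. For a harmonic quartic form $Y$, we have $\Delta(|\xi|^2Y)=64Y$. Applying $\Delta$ to the harmonic decomposition of $p^3$ therefore gives $[p^3]_4=\frac38[pr]_4$. Hence
$$0=[W]_4=\big(752\cdot\tfrac38-336\big)[pr]_4=-54\,[pr]_4.$$
Thus $|\xi|^2$ divides $pr$, and by irreducibility it divides $p$ or $r$. If it divides $p$, then $Q=0$, because $Q$ is traceless. So either $Q=0$, or $Q^2=\lambda I$ for some $\lambda>0$.

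*Step 4: The component of degree two.* Suppose that $Q^2=\lambda I$ with $\lambda>0$. Then $T=24\lambda$, and $r=\lambda$ on $\mathbb S$. The fourth moments of $\mathbb S$ give
$$\mathbb E_{\mathbb S}\,p^2=\frac{48\lambda}{624},\qquad \mathbb E_{\mathbb S}\big[p\langle u,\xi\rangle\langle Qu,\xi\rangle\big]=\frac{2\lambda|u|^2}{624}.$$
Pairing (20) with $p$, we obtain
$$0=\mathbb E_{\mathbb S}[pW]=75\cdot\frac{44\lambda|u|^2}{624}+\mathbb E_{\mathbb S}\big[p^2(752p^2+96\lambda)\big]>0.$$
This contradiction shows that $Q=0$.

*Step 5: The displacement.* Since $k\ne0$ in $\mathbb T$ and $V$ generates $\Lambda$, some $v\in V$ has $\theta_v\notin2\pi\mathbb Z$. By (17), $\langle u,v\rangle=0$.

Let $w\in V$ satisfy $\langle w,v\rangle=2$. At least one of $\theta_w$ and $\theta_{v-w}$ lies outside $2\pi\mathbb Z$. Hence $u$ is orthogonal to one of $w$ and $v-w$, and therefore to both. By (L3), these vectors span $\mathbb R^{24}$. Thus $u=0$. $\blacksquare$
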